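\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Aw}{{\bf A3w}}
\newcommand{\CPCP}{\mathbf{CP}^2\#\overline{\mathbf{CP}}{}^2}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Isom}{Isom}

\begin{document}

\title[Topology and the Ma--Trudinger--Wang condition]
{A topological obstruction to the continuity of optimal maps, and a soul theorem for the Ma--Trudinger--Wang condition}
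\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Continuity of optimal maps on a Riemannian manifold requires the condition \Aw\ of Ma, Trudinger and Wang, which implies nonnegative sectional curvature. We show that the two curvature conditions are topologically different: there is a closed manifold which admits nonnegative sectional curvature but no \Aw\ metric. For every metric on it, some pair of smooth positive densities has a discontinuous optimal map. We also show that every complete noncompact \Aw\ manifold has a soul whose normal exponential map is a diffeomorphism. If the manifold is noncontractible, or non-negatively cross-curved, its metric is given by an explicit formula in terms of the soul, the normal connection and the curvature tensor along the soul.
\end{abstract}
\maketitle

\section{Introduction}

This paper asks which manifolds can carry a Riemannian metric whose optimal transport maps are continuous. Background may be found in \cite{V} for optimal transport, \cite{CE} for comparison geometry and \cite{Br} for group actions.

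\subsection{Background: regularity of optimal maps and nonnegative curvature}

Let $M$ be a smooth, connected, complete Riemannian manifold with the cost $c=\frac12\dist^2$. Write $\bar I(x)$ for the set of \emph{minimizing} vectors $p\in T_xM$, those with $\dist(x,\exp_xp)=|p|$. It is the closure of the injectivity domain $I(x)=\bigcup_{0\le r<1}r\bar I(x)$. For $p\in I(x)$ define two symmetric forms on $T_xM$ by
\[
A(p)=\Hess c(\cdot,\exp_xp)\big|_x,\qquad G(p)=\langle\cdot,\cdot\rangle-A(p).
\]

\begin{definition}[\bf A3w and non-negative cross-curvature]
The manifold $M$ is \Aw\ \cite{MTW,TW} if
\begin{equation}\label{mtw}
\frac{d^2}{ds^2}\Big|_{s=0}G(p+s\eta)(\xi,\xi)\ge0
\end{equation}
for all $x\in M$, $p\in I(x)$ and orthogonal $\xi,\eta\in T_xM$. It is \emph{non-negatively cross-curved} \cite{KM,KM2} if \eqref{mtw} holds for all $\xi,\eta$. Either condition is said to hold \emph{near the diagonal} if it holds for $(x,p)$ in some neighbourhood of the zero section.
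\end{definition}

If a closed manifold is not \Aw, then there are smooth positive probability densities whose optimal map is discontinuous. This is due to Loeper \cite{L}; see also \cite{FRV}. Conversely, the recent preprints \cite{O1,O2} show that on a closed \Aw\ manifold the injectivity domains are convex, and optimal maps between densities bounded away from zero and infinity are bi-H\"older. Continuity of optimal maps is therefore equivalent to \Aw, and the remaining problem is to understand which manifolds satisfy it.

Kim and McCann \cite{KM} proved that round spheres are non-negatively cross-curved, and that this property passes to products and to Riemannian submersion quotients. Further \Aw\ manifolds include nearly round spheres \cite{FRV2} and biquotients of compact Lie groups \cite{LPZ}. In the other direction, \Aw\ implies nonnegative sectional curvature \cite{L}, and Kim \cite{K} found positively curved metrics which violate it. Such counterexamples concern particular metrics. To our knowledge it has remained open whether every nonnegatively curved closed manifold carries \emph{some} \Aw\ metric.

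\subsection{Main results}

Our first theorem answers this question negatively.

\begin{theorem}[\bf A topological obstruction]\label{T:closed}
There is a closed $15$-dimensional manifold $M$ with the following properties.

\noindent 1) $M$ admits a metric of nonnegative sectional curvature.

\noindent 2) A finite cover of $M$ admits a non-negatively cross-curved metric.

\noindent 3) No complete Riemannian manifold homotopy equivalent to $M$ is \Aw, even near the diagonal.
\end{theorem}

The manifold is an explicit bundle with fibre $\CPCP$ over a flat manifold. It is constructed in Section~\ref{S:closed}, where the theorem is proved.

\begin{corollary}[\bf Discontinuity for every metric]
In each dimension $n\ge15$ there is a closed manifold which admits nonnegative sectional curvature, and on which every Riemannian metric has a discontinuous optimal map between some pair of smooth positive densities.
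\end{corollary}

\begin{proof}
Take $M\times T^{n-15}$. An \Aw\ metric would lift to a complete metric on $M\times\R^{n-15}$ which is \Aw\ near the diagonal. So there is none, and Loeper's theorem applies.
\end{proof}

The second theorem describes noncompact \Aw\ manifolds. Here we call any closed totally convex submanifold $S$ without boundary a \emph{soul}, and denote its normal bundle by $\nu$. For $v\in\nu_x$ the normal connection identifies $T_v\nu$ with $T_xS\oplus\nu_x=T_xM$. Let $R_v=R(\cdot,v)v$ be the Jacobi operator on $T_xM$.

\begin{theorem}[\bf Soul theorem for A3w]\label{T:open}
Let $M$ be complete, noncompact and \Aw.

\noindent 1) There is a compact soul $S$ for which $\exp^\perp:\nu\to M$ is a diffeomorphism.

\noindent 2) Suppose that $M$ is not contractible, or that $M$ is non-negatively cross-curved. Then at every $v\in\nu$ the metric pulled back by $\exp^\perp$ is
\begin{equation}\label{formula}
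\big\langle(\Id+\tfrac13R_v)^{-1}\,\cdot\,,\,\cdot\,\big\rangle .
\end{equation}
\end{theorem}

In 2), the inverse metric is a quadratic polynomial along each fibre, so the geometry along $S$ determines all of $M$. Nothing of this kind follows from nonnegative sectional curvature, as convex surfaces in $\R^3$ show. The theorem yields a partial converse to the constructions of \cite{KM}.

\begin{corollary}[\bf Rigidity of open manifolds]\label{C:open}
Let $M^n$ be complete and noncompact.

\noindent 1) If $M$ is contractible and non-negatively cross-curved, it is determined up to isometry by its curvature tensor at one point. If in addition its sectional curvature is positive, it has linear volume growth.

\noindent 2) If $n=2$, then $M$ is non-negatively cross-curved if and only if it is flat or is the quotient of $\R^3$ by a one-parameter group of screw motions.

\noindent 3) In the setting of Theorem~\ref{T:open}(2), suppose the curvature operator is positive definite on $\Lambda^2\nu_x$ for every $x\in S$. Then $M$ is a Riemannian submersion quotient of a Riemannian product $P\times\R^k$ with $P$ compact.
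\end{corollary}

\begin{remark}[\bf Scope]
The example in Theorem~\ref{T:closed} has infinite fundamental group, and we do not claim that its dimension is optimal. The simply connected case remains open. Positive sectional curvature implies \Aw\ near the diagonal, so a simply connected example with properties 1) and 3) would also separate nonnegative from positive curvature. In Theorem~\ref{T:open} we do not determine which curvature tensors occur.
\end{remark}

\begin{remark}[\bf Earlier ideas]
The proof of Theorem~\ref{T:closed} starts from the observation of \cite{KM} that the factors of an \Aw\ product are non-negatively cross-curved. The topology of $M$ then forces a finite symmetry group on a four-dimensional factor. This symmetry forces a point of zero curvature on a non-flat totally geodesic surface, which cross-curvature forbids. The closest precedent we know is the use of cohomogeneity one symmetry by Verdiani and Ziller \cite{VZ} to exclude invariant analytic metrics of nonnegative curvature. Planes of zero curvature were used to violate \Aw\ by Kim \cite{K} and Lee \cite{Le}, and Step 3 of Section~\ref{S:soul} is related to Kim's argument. Section~\ref{S:dasm} adapts the argument of \cite{O1} from closed to open manifolds. Section~\ref{S:soul} builds on the soul construction of Cheeger and Gromoll \cite{CG}, and its flat strips are analogues of Perelman's \cite{P}.
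\end{remark}

Section~\ref{S:pre} collects local facts. Section~\ref{S:four} proves an equivariant obstruction in dimension four, and Section~\ref{S:closed} converts it into Theorem~\ref{T:closed}. Section~\ref{S:dasm} establishes Loeper's maximum principle on open manifolds. Theorem~\ref{T:open} and Corollary~\ref{C:open} are proved in Section~\ref{S:soul}.

\section{Preliminaries}\label{S:pre}

Call $p\in T_xM$ \emph{nonconjugate} if $E_p:=d(\exp_x)_p$ is invertible. For $(z,q)$ near such an $(x,p)$, the formula $\hat c(z,\exp_zq)=|q|^2/2$ defines a smooth branch of the cost. Its Hessian extends $A$ and $G$ smoothly to all nonconjugate vectors. We identify symmetric forms with operators. The following identities are standard consequences of the Jacobi equation:
\begin{gather}
G(p)p=0,\qquad G(p)=\tfrac13R_p+O(|p|^3),\label{basic}\\
\frac{d}{dt}\,\frac{A(tp)}{t}=-\frac1{t^2}\,(E_{tp}^*E_{tp})^{-1}<0.\label{radial}
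\end{gather}

For $p\in I(x)$, the number $A(p)(\xi,\xi)$ is the minimum of the index form over fields along $\gamma_p(t)=\exp_x(tp)$ which equal $\xi$ at $t=0$ and vanish at $t=1$. Testing with $(1-t)$ times the parallel translate of $\xi$ shows that nonnegative sectional curvature implies $G(p)\ge0$, and that in this case
\begin{equation}\label{parallel}
G(p)\xi=0\iff\text{the parallel translate of $\xi$ along $\gamma_p|_{[0,1]}$ is a Jacobi field.}
\end{equation}

\begin{lemma}[\bf The conditions near the diagonal]\label{L:local}
Both \Aw\ and non-negative cross-curvature near the diagonal pass to Riemannian covers and to complete totally geodesic submanifolds. Both imply nonnegative sectional curvature. If $X\times\R^m$ is \Aw\ near the diagonal and $m\ge1$, then $X$ is non-negatively cross-curved near the diagonal.
\end{lemma}

\begin{proof}
For small $p$, the form $G(p)$ is unchanged by a covering and restricts to the corresponding form of a totally geodesic submanifold. By \eqref{basic}, inequality \eqref{mtw} at $p=0$ says $\langle R_\eta\xi,\xi\rangle\ge0$. On $X\times\R^m$ the left side of \eqref{mtw} does not depend on the Euclidean components of $\xi$ and $\eta$, and these can be chosen to make $\xi\perp\eta$.
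\end{proof}

\begin{lemma}[\bf Zero curvature spreads on surfaces]\label{L:surface}
Let $\Sigma$ be a connected surface which is non-negatively cross-curved near the diagonal. If its Gauss curvature $K$ vanishes at one point, then $\Sigma$ is flat.
\end{lemma}

\begin{proof}
Let $K(x)=0$. By \eqref{basic}, on a small disc in $T_x\Sigma$ we have
\[
G(p)(\xi,\xi)=\varphi(p)\,(\xi\wedge p)^2,
\]
where $\varphi\ge0$ is continuous, is smooth away from $0$, and $\varphi(0)=K(x)/3=0$. Put $a=\xi\wedge p$ and $b=\xi\wedge\eta$. Then \eqref{mtw} reads
\[
\varphi_{\eta\eta}\,a^2+4\varphi_\eta\,ab+2\varphi\,b^2\ge0 .
\]
When $p$ and $\eta$ are independent, the pair $(a,b)$ is arbitrary, so $\varphi\varphi_{\eta\eta}\ge2\varphi_\eta^2$. By continuity this holds for all $\eta$ and all $p\neq0$. Hence $1/\varphi$ is concave on each open radial interval where $\varphi>0$.

A concave function on a bounded interval is bounded above, so $\varphi$ cannot tend to zero at an end of such an interval. Since $\varphi(0)=0$, it vanishes on the whole disc. By \eqref{parallel}, $K=0$ near $x$. The zero set of $K$ is thus open and closed.
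\end{proof}

\section{Symmetry and cross-curvature in dimension four}\label{S:four}

In this section $X$ is a closed Riemannian $4$-manifold homotopy equivalent to $\CPCP$. Fix an orientation and a basis $e_1,e_2$ of $H^2(X;\Z)\cong H_2(X;\Z)$ with
\[
e_1\cdot e_1=1,\qquad e_2\cdot e_2=-1,\qquad e_1\cdot e_2=0 .
\]

\begin{definition}[\bf admissible pair]
An \emph{admissible pair} $(\tau,W)$ consists of an isometry $\tau$ of order $5$ and a finite $2$-group $W$ of isometries of $X$ such that
\[
w\tau w^{-1}=\tau^{\chi_0(w)},\qquad w^*e_i=\chi_i(w)\,e_i\qquad(w\in W,\ i=1,2)
\]
for a surjective homomorphism $\chi=(\chi_0,\chi_1,\chi_2):W\to\{\pm1\}^3$.
\end{definition}

All these isometries preserve orientation. Moreover $\tau$ acts trivially on cohomology, because the automorphism group of the intersection form is a $2$-group.

\begin{theorem}[\bf Equivariant obstruction]\label{T:four}
If $X$ has an admissible pair, it is not non-negatively cross-curved near the diagonal.
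\end{theorem}

We recall the facts about group actions that the proof uses. Let $g\ne\Id$ be an orientation-preserving isometry of $X$ of finite order. Its fixed set is a finite disjoint union of points and closed totally geodesic surfaces. The surfaces are orientable if the order is odd.
\begin{itemize}
\item[(a)] (Lefschetz) The Euler characteristic of $\Fix g$ is $2+\tr(g^*|H^2)$.
\item[(b)] (Smith \cite{Br}) If $g^2=\Id$, then $\dim H^*(\Fix g;\F_2)\le4$.
\item[(c)] (Atiyah--Singer \cite{AS}) Put $\sign g=\tr(g^*|H^2_+)-\tr(g^*|H^2_-)$. If $\Fix g$ is finite, with oriented rotation angles $(\alpha,\beta)$ at its points, then $\sign g=-\sum\cot\frac\alpha2\cot\frac\beta2$. If $g^2=\Id$ and $\Fix g$ is an orientable surface $\Sigma$, then $\sign g=\Sigma\cdot\Sigma$.
\item[(d)] (Arnold \cite{Ar}) If $g^2=\Id$ and $\Sigma$ is the two-dimensional part of $\Fix g$, then $e\cdot g_*e\equiv e\cdot\Sigma\pmod 2$ for all $e\in H_2(X)$.
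\item[(e)] (Borel localization \cite{Br}) If $g$ has order $5$ and $u$ generates $H^2(\Z_5;\F_5)$, then the restriction $H^*_{\Z_5}(X;\F_5)\to H^*_{\Z_5}(\Fix g;\F_5)$ becomes an isomorphism after inverting $u$.
\end{itemize}

We also need a characteristic class. Let a discrete group $\Pi$ act on $X$, and let $X_\Pi=(X\times E\Pi)/\Pi\to B\Pi$ be the Borel fibration. In the next two lemmas cohomology has coefficients in $\F_5$.

\begin{lemma}[\bf A characteristic class]\label{L:kappa}
Suppose $\Pi$ acts trivially on $H^*(X)$. Then $e_1,e_2$ have unique lifts $\tilde e_1,\tilde e_2\in H^2(X_\Pi)$ with $\tilde e_1\tilde e_2\in H^4(\Pi)$. The $H^*(\Pi)$-module $H^*(X_\Pi)$ is free on $1,\tilde e_1,\tilde e_2,\tilde e_1^2$, and
\[
\tilde e_1^2+\tilde e_2^2=\alpha_1\tilde e_1+\alpha_2\tilde e_2+\kappa
\]
for unique $\alpha_i\in H^2(\Pi)$ and $\kappa=\kappa(X,\Pi)\in H^4(\Pi)$. The class $\kappa$ is natural under pull-back and under fibre homotopy equivalences matching the bases $e_1,e_2$.
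\end{lemma}

\begin{proof}
In the Serre spectral sequence $d_2=0$, since $X$ has only even cohomology. Applying $d_3$ to $e_1e_2=0$ gives $d_3e_1\otimes e_2+d_3e_2\otimes e_1=0$, so $d_3e_i=0$. Thus lifts exist, and the Leray--Hirsch theorem gives the basis.

For any lifts, $\tilde e_1\tilde e_2$ and $\tilde e_1^2+\tilde e_2^2$ vanish on the fibre, so they are combinations of $1,\tilde e_1,\tilde e_2$. There is exactly one way to add classes in $H^2(\Pi)$ to the lifts so as to remove the linear terms from $\tilde e_1\tilde e_2$. Naturality follows from uniqueness.
\end{proof}

The next two lemmas require no assumption on curvature.

\begin{lemma}[\bf Four fixed points]\label{L:fixed}
Let $(\tau,W)$ be admissible. Then $\kappa(X,\langle\tau\rangle)$ is a nonzero multiple of $u^2$, and $\Fix\tau$ consists of four points $x_1^\pm,x_2^\pm$. An element $w\in W$ fixes $x_i^+$ and $x_i^-$ if $\chi_i(w)=\chi_0(w)$, and interchanges them otherwise.
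\end{lemma}

\begin{proof}
The group $W$ acts on $H^*(X_{\langle\tau\rangle})$ by $u\mapsto\chi_0u$. By uniqueness of the lifts, it also acts by $\tilde e_i\mapsto\chi_i\tilde e_i$. Invariance under the elements with $\chi_0=1$ forces
\[
\tilde e_1\tilde e_2=0,\qquad \tilde e_1^2+\tilde e_2^2=ku^2\quad\text{for some }k\in\F_5 .
\]
By (e), $\dim H^*(\Fix\tau)=4$. By (a), this cohomology lies in even degrees, so $\Fix\tau$ consists of points and spheres. Setting $u=1$ in the even part of (e) gives an isomorphism of ungraded algebras
\[
H^*(\Fix\tau)\cong\F_5[y_1,y_2]/(y_1y_2,\ y_1^2+y_2^2-k).
\]
If $k=0$ this algebra is local, so $\Fix\tau$ is a single point or sphere. That is incompatible with dimension $4$. Hence $k\ne0$, the algebra is reduced, and there are no spheres.

At the four fixed points $(\tilde e_1,\tilde e_2)$ therefore restricts to $(\pm su,0)$ and $(0,\pm su)$, where $s^2=k$. Call these points $x_1^\pm$ and $x_2^\pm$. The action of $W$ on $u$ and $\tilde e_i$ gives the last assertion.
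\end{proof}

\begin{lemma}[\bf Unequal rotation angles]\label{L:angles}
Let $(\tau,W)$ be admissible. At some fixed point, $d\tau$ rotates one plane by $2\pi/5$ and the orthogonal plane by $4\pi/5$.
\end{lemma}

\begin{proof}
Suppose not. Then at each fixed point $d\tau$ is multiplication by $e^{i\theta}$ for a unique orthogonal complex structure and a unique $\theta\in\{2\pi/5,4\pi/5\}$. Let $\varepsilon=\pm1$ compare the complex orientation with that of $X$. The points $x_i^+$ and $x_i^-$ have the same $(\theta,\varepsilon)$, since an element commuting with $\tau$ interchanges them.

Choose $w\in W$ with $\chi(w)=(1,1,-1)$. It commutes with $\tau$, fixes $x_1^\pm$ and interchanges $x_2^\pm$. Also $\sign w=\sign\tau w=2$.

\emph{Case 1: $w^2=\Id$.} Here $\Fix\tau w=\Fix\tau\cap\Fix w=\{x_1^\pm\}$. At each of these points $dw$ is complex linear, with eigenvalues $(1,-1)$ or $(-1,-1)$. The corresponding contribution to $\sign\tau w$ in (c) is $\varepsilon$ or $-\varepsilon\tan^2\frac\theta2$. Since $\tan^2\frac\theta2=5\pm2\sqrt5$ is irrational and is the same at both points, both are of the first type.

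By (b), $\Fix w$ has at most four components, so $\tau$ preserves each. An isolated point of $\Fix w$ would thus be one of $x_1^\pm$, which we have just excluded. So $\Fix w$ is a closed surface $\Sigma$ of Euler characteristic $2$, and by (b) it is a single sphere. Its class is $w$-invariant, hence equals $me_1$ for an integer $m$. But (c) gives $m^2=2$, a contradiction.

\emph{Case 2: $w^2\ne\Id$.} Let $z$ be the involution in the group generated by $w^2$. It acts trivially on homology, so by (a) and (b) its fixed set consists of points and at most two spheres. Since $e_1\cdot e_1$ is odd, (d) shows that the sum of these spheres is nonzero in $H_2(X;\F_2)$. As $w$ acts trivially on $H_2(X;\F_2)$, it cannot interchange two of them. Thus there is a sphere $\Sigma$ invariant under both $w$ and $\tau$. Its class is a multiple of $e_1$ or of $e_2$, so
\begin{equation}\label{square}
\Sigma\cdot\Sigma=\pm m^2\equiv0\text{ or }\pm1\pmod5 .
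\end{equation}

The action of $\tau$ on $\Sigma$ is conjugate to a rotation. Its two poles form a $w$-invariant pair, hence are $x_i^+,x_i^-$ for some $i$, and have the same $\varepsilon$. Orient $\Sigma$ and its normal bundle compatibly with $X$. If the tangential weights of $\tau$ at the poles are $b,-b\in\Z_5\setminus\{0\}$, the normal weights are $\varepsilon b,-\varepsilon b$. For an equivariant line bundle over $\Sigma$, the difference of the weights at the poles is $b$ times the Euler number. Therefore $\Sigma\cdot\Sigma\equiv2\varepsilon\pmod5$, contradicting \eqref{square}.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{T:four}]
Suppose $X$ is non-negatively cross-curved near the diagonal. Let $x\in\{x_i^\pm\}$ be the point given by Lemma~\ref{L:angles}, and let $T_xX=P_1\oplus P_2$ be the splitting into the two rotated planes. Call a plane \emph{mixed} if it is spanned by a line in $P_1$ and a line in $P_2$.

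If these lines have angular coordinates $\alpha$ and $\beta$, the sectional curvature of the mixed plane is a linear combination of the functions $e^{\sqrt{-1}(k\alpha+l\beta)}$ with $k,l\in\{0,\pm2\}$. Invariance under $\tau$ allows only terms with $k+2l\equiv0\pmod5$, that is, $k=l=0$. So \emph{all mixed planes at $x$ have the same curvature}.

Choose $w,w'\in W$ with $\chi_0=\chi_i=-1$ on both, and with the remaining character equal to $-1$ on $w$ and to $+1$ on $w'$. Both fix $x$ by Lemma~\ref{L:fixed}. Since they conjugate $\tau$ to its inverse, their differentials preserve $P_1$ and $P_2$ and act on each as a reflection. An isometry is determined by its differential at a fixed point, so $w$ and $w'$ are involutions. The components $\Sigma\subset\Fix w$ and $\Sigma'\subset\Fix w'$ through $x$ are totally geodesic surfaces tangent to mixed planes.

By (a), $\Fix w$ has Euler characteristic $0$. Each of its components is a point or a nonnegatively curved surface, so $\Sigma$ is flat by Gauss--Bonnet. Hence all mixed planes at $x$ have curvature zero, and the Gauss curvature of $\Sigma'$ vanishes at $x$. By Lemmas~\ref{L:local} and~\ref{L:surface}, $\Sigma'$ is a flat torus or Klein bottle. Then $\dim H^*(\Sigma';\F_2)=4$, and (b) gives $\Fix w'=\Sigma'$. But $\Fix w'$ has Euler characteristic $2$ by (a), a contradiction.
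\end{proof}

\section{A closed manifold without A3w metrics}\label{S:closed}

We first exhibit an admissible pair for a metric of nonnegative sectional curvature. We then build a bundle whose homotopy type forces such a pair to exist.

\subsection*{Step 1: the fibre}
Let $S^3$ be the unit quaternions and $Q=\{\pm1,\pm i,\pm j,\pm k\}$. Form $N$ from $S^3\times[-1,1]$ by collapsing each circle $\{qe^{i\theta}\}\times\{-1\}$ and each circle $\{qe^{j\theta}\}\times\{1\}$ to a point. The two ends become disjoint spheres $S_1$ and $S_2$. The group $S^3\times Q$ acts on $N$ by $(l,r)\cdot(q,t)=(lqr^{-1},t)$.

The two circle fibrations of $S^3$ differ by a right translation, which is isotopic to the identity. So $N$ is diffeomorphic to the double of the Hopf disc bundle:
\begin{equation}\label{N}
N\cong\CPCP\cong(S^3\times S^2)/S^1 .
\end{equation}
We take $e_i=[S_i]$. Left multiplications act trivially on homology. The element $(1,i)$ is the identity on $S_1$ and is antipodal on $S_2$, while $(1,j)$ does the reverse.

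Cheeger's gluing \cite{Ch} (see also \cite{GZ}) gives $N$ an invariant metric of nonnegative sectional curvature, as follows. Multiply the round metric of $S^3$ by $4/3$ along the circles $qe^{i\theta}$. The resulting Berger metric is nonnegatively curved. Let $D^2$ be a nonnegatively curved disc of revolution which near its boundary is a cylinder of radius $2$. The quotient $(S^3\times D^2)/S^1$ is nonnegatively curved. Near its boundary it is the product of an interval with the unit round sphere, because $\frac34+\frac14=1$. Its metric is invariant under $S^3\times Q$, since $Q$ normalizes the circle. Do the same with $j$ in place of $i$, and glue.

Put $\zeta=e^{2\pi i/5}$. The isometry $(\zeta,1)$ and the group generated by $(j,1)$, $(1,i)$, $(1,j)$ form an admissible pair on $N$. By Lemma~\ref{L:fixed},
\begin{equation}\label{kappaN}
\kappa(N,\langle\zeta\rangle)\ \text{ is a nonzero multiple of }u^2 .
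\end{equation}

\subsection*{Step 2: the bundle}
Let
\[
\Pi_0=\langle a_1,a_2,a_3\mid a_1a_2a_1^{-1}=a_2^{-1},\ a_3\text{ central}\rangle
\]
be the fundamental group of the product of a flat Klein bottle and a circle. Let $\Lambda=\Z[\zeta]\oplus\Z[\zeta]\cong\Z^8$. Form $\Pi=\Lambda\rtimes\Pi_0$, where $a_1,a_2,a_3$ act on $\Lambda$ by multiplication by
\[
(\zeta,1),\qquad(1,1),\qquad(-1,-\zeta),
\]
respectively. This action has finite image, so it preserves an inner product. Thus $\Pi$ acts freely, properly and cocompactly by Euclidean isometries on $(\Lambda\otimes\R)\times\R^3=\R^{11}$.

Let $\ell:\Z[\zeta]\to\Z_5$ be the ring homomorphism with $\ell(\zeta)=1$. Define $\rho_0:\Pi\to S^3\times Q$ by
\begin{gather*}
\rho_0(\lambda_1,\lambda_2)=(\zeta^{\ell(\lambda_1)+\ell(\lambda_2)},1),\\
\rho_0(a_1)=(1,i),\qquad\rho_0(a_2)=(1,j),\qquad\rho_0(a_3)=(j,1).
\end{gather*}
The relations hold because $iji^{-1}=j^{-1}$ and $j\zeta j^{-1}=\zeta^{-1}$. Set
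\[
M=(N\times\R^{11})/\Pi .
\]

The product metric descends to $M$, which proves assertion 1) of Theorem~\ref{T:closed}. Since $\rho_0$ has finite image, $M$ is finitely covered by $N\times T^{11}$. By \eqref{N} this cover has a metric which is a Riemannian submersion quotient of $S^3\times S^2\times\R^{11}$. That metric is non-negatively cross-curved by \cite[Theorem 1.2]{KM}, which proves assertion 2).

\subsection*{Step 3: the characteristic class does not vanish}
The elements $a_1^4$ and $a_3^4$ commute and lie in $\ker\rho_0$. They act on $\Lambda$ by $(\zeta^{-1},1)$ and $(1,\zeta^{-1})$. Hence
\[
\Pi':=\Lambda\rtimes\langle a_1^4,a_3^4\rangle\cong\Delta\times\Delta,\qquad\Delta=\Z[\zeta]\rtimes_{\zeta^{-1}}\Z .
\]
We have $H_1(\Delta;\Z)=\Z_5\oplus\Z$, and $\ell$ extends to the projection onto the first summand. This homomorphism does not lift to $\Z_{25}$, so its Bockstein $u_0\in H^2(\Delta;\F_5)$ is nonzero.

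The group $\Pi'$ acts on $N$ through $\langle\zeta\rangle$, and a suitable generator $u$ pulls back to $u_0\otimes1+1\otimes u_0$. The square of this class has the nonzero K\"unneth component $2\,u_0\otimes u_0$. By \eqref{kappaN},
\begin{equation}\label{kappaPi}
\kappa(N,\Pi')\ne0 .
\end{equation}

\subsection*{Step 4: every nonnegatively curved metric produces an admissible pair}

\begin{proof}[\bf Proof of Theorem~\ref{T:closed}(3)]
Suppose $Y$ is complete, homotopy equivalent to $M$, and \Aw\ near the diagonal. By Lemma~\ref{L:local} and the soul theorem \cite{CG}, we may replace $Y$ by a soul and assume that it is closed.

By the splitting theorem \cite{CG}, the universal cover of $Y$ is a Riemannian product $X\times\R^m$ with $X$ compact, and its isometries preserve the splitting. Here $m\ge1$ because $\Pi$ is infinite. So $X$ is non-negatively cross-curved near the diagonal, by Lemma~\ref{L:local}. The deck transformations define a homomorphism $\rho$ from $\Pi$ to the compact Lie group $\Isom(X)$.

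Lifting a homotopy equivalence $M\to Y$ gives $\Pi$-equivariant maps
\[
N\longleftarrow N\times\R^{11}\longrightarrow X\times\R^m\longrightarrow X,
\]
each of which is a homotopy equivalence. Thus $X$ is as in Section~\ref{S:four}, and $\Pi$ acts on $H^*(X)$ as it does on $H^*(N)$. The Borel fibrations are fibre homotopy equivalent, so $\kappa(X,\Pi')\neq0$ by \eqref{kappaPi}.

Let $L$ be the closure of $\rho(\Lambda)$, a compact abelian Lie group. We claim that $L$ contains an element $\tau$ of order $5$. Otherwise $L$ is finite of order prime to $5$, and
\[
\Pi''=(\Lambda\cap\ker\rho)\rtimes\langle a_1^4,a_3^4\rangle
\]
has index prime to $5$ in $\Pi'$. By transfer, $\kappa(X,\Pi'')\ne0$. But $\Pi''$ acts on $X$ through $\Z^2$, so this class is pulled back from $H^4(\Z^2;\F_5)=0$. This proves the claim.

The elements $a_1^5$ and $a_2$ centralize $\Lambda$, and $a_3^5$ acts on it by $-1$. Their images under $\rho$ therefore centralize or invert $\tau$. Let $H$ be the closed group generated by these three images. Its actions on $\tau,e_1,e_2$ define a continuous homomorphism $\chi:H\to\{\pm1\}^3$, whose values on the generators are
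\[
(1,1,-1),\qquad(1,-1,1),\qquad(-1,1,1).
\]
A compact Lie group has a finite subgroup meeting every component \cite{BS}. If $W$ is a Sylow $2$-subgroup of such a subgroup of $H$, then $\chi|_W$ is onto. So $(\tau,W)$ is admissible, contradicting Theorem~\ref{T:four}.
\end{proof}

\section{Loeper's maximum principle on open manifolds}\label{S:dasm}

From now on $M^n$ is complete, noncompact and \Aw. For $p\in T_xM$ define the \emph{mountain}
\[
f_p=\tfrac12|p|^2-c(\cdot,\exp_xp).
\]
Note that $f_p(x)\ge0$, with equality exactly when $p$ is minimizing. If $Tp$ is minimizing, the triangle inequality gives
\begin{equation}\label{mono}
f_{tp}/t\le f_{Tp}/T\quad\text{for }0<t<T,\quad\text{with equality only at $x$.}
\end{equation}

The following theorem is proved for closed manifolds in \cite{O1}. We follow the strategy of that paper, using a truncation to restore compactness, and include the details.

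\begin{theorem}[\bf Global maximum principle]\label{T:dasm}
If $p_0,p_1\in\bar I(x)$ and $p\in[p_0,p_1]$, then $p\in\bar I(x)$ and $f_p\le\max[f_{p_0},f_{p_1}]$ on $M$.
\end{theorem}

\begin{lemma}[\bf No conjugate points in minimizing hulls]\label{L:nonconj}
If the convex hull of finitely many nonconjugate vectors lies in $\bar I(x)$, all its points are nonconjugate.
\end{lemma}

\begin{proof}
By induction it suffices to treat a segment $\{q+se:-l_0\le s\le l_1\}$ with nonconjugate endpoints and $l_0,l_1>0$. Suppose $0\ne k\in\ker E_q$. By the Gauss lemma $k\perp q$.

Let $J_q$ be the Jacobi field along $\gamma_q$ with $J_q(0)=J_q(1)=0$ and $J_q'(0)=k$. For $p$ near $q$, let $J_p$ be the field along $\gamma_p$ with the same components in a parallel frame, and let $P(p)$ be its index form. Then $P$ is smooth, vanishes at $q$, and is positive on $I(x)$. Test $A(p)(\xi,\xi)$ with $(1-t)\xi(t)+\lambda J_p$, where $\xi(t)$ is parallel, and minimize over $\lambda$. At $p=q$ the index form pairs the two fields to $-\langle\xi,k\rangle$. So if $\langle\xi,k\rangle\ne0$, there are $\delta,C>0$ with
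\begin{equation}\label{blowup}
G(p)(\xi,\xi)\ge\delta/P(p)-C\qquad\text{for $p\in I(x)$ near $q$.}
\end{equation}

For $r<1$ the segment $r(q+se)$ lies in $I(x)$. If $\xi\perp e$, then \Aw\ along it bounds $G(rq)(\xi,\xi)$ above as $r\uparrow1$. By \eqref{blowup}, $k$ must be parallel to $e$. In particular $e\perp q$.

Since $P\ge0$ on the original segment, $P(q+se)=O(s^2)$. Taking $r=1-s^2$, we also have $P(r(q+se))=O(s^2)$. By \eqref{basic} and \eqref{blowup},
\[
G(r(q+se))(q,q)=s^2\,G(r(q+se))(e,e)
\]
stays bounded away from zero as $s\downarrow0$. On the other hand, $\sigma\mapsto G(r(q+\sigma e))(q,q)$ is convex by \Aw. It vanishes at $0$ and is bounded at $l_1$ uniformly in $r$. Its value at $\sigma=s$ is therefore $O(s)$, a contradiction.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{T:dasm}]
Fix $L>0$ and put $\psi=\max[f_{p_0},f_{p_1},-L]$. This function is semiconvex and is constant outside a compact set. Call $q\in T_zM$ \emph{active} if $\psi\ge\psi(z)+f_q$ on $M$. Active vectors are minimizing and form a closed set. By the first variation formula, the subdifferential $\partial\psi(z)$ is the convex hull of the active vectors at $z$. The graph
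\[
\Gamma=\{(z,p):p\in\partial\psi(z)\}
\]
is closed, and it coincides with the zero section outside a compact set. Define the proper maps $\Psi_t:\Gamma\to M$ by $\Psi_t(z,p)=\exp_z(tp)$. Observe that
\begin{equation}\label{onto}
\begin{gathered}
\text{if $z$ minimizes $\psi+c(\cdot,y)/t$, and $tp\in\bar I(z)$ satisfies $\exp_z(tp)=y$,}\\
\text{then $(z,p)\in\Gamma$.}
\end{gathered}
\end{equation}
In particular $\Psi_t$ is onto.

Call $t\in(0,1]$ \emph{good} if $\psi\ge\psi(z)+f_{tp}/t$ for all $(z,p)\in\Gamma$. This implies $tp\in\bar I(z)$. Small $t$ are good. Indeed, on a small ball of fixed radius $f_{tp}(\exp_zh)/t\le\langle p,h\rangle-|h|^2/4t$, while outside that ball $f_{tp}/t\to-\infty$ as $t\downarrow0$. Both statements are uniform on compact subsets of $\Gamma$, and $\psi$ is semiconvex and bounded. Elsewhere on $\Gamma$ we have $p=0$ and $\psi(z)=\min\psi$, so there is nothing to check.

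By \eqref{mono} and continuity, the good values form an interval $(0,T]$. Let $t<T$. If $(z,p)$ and $(z',p')$ have the same image $y$ under $\Psi_t$, then both $z$ and $z'$ minimize $\psi+c(\cdot,y)/t$. The equality case of \eqref{mono} gives $z=z'$, and then $p=p'$. So $\Psi_t$ is a homeomorphism, and $\Gamma$ is a connected topological $n$-manifold.

Suppose $T<1$, and fix $t'\in(T,1)$. We claim that $\Psi_t$ is locally injective for all $t$ near $T$. If not, there are $t_k\to T$ and distinct points $(z_k,p_k),(z_k',p_k')\in\Gamma$ which have the same image $y_k$ under $\Psi_{t_k}$ and converge to the same limit $(z,p)$. By Lemma~\ref{L:nonconj}, $Tp$ is nonconjugate. Hence $z_k\ne z_k'$ for large $k$, and there is a smooth branch $\hat c$ of the cost at $(z,Tp)$. By symmetry we may assume that
\[
\psi(z_k')+\hat c(z_k',y_k)/t_k\le\psi(z_k)+\hat c(z_k,y_k)/t_k .
\]

Write $z_k'=\exp_{z_k}(r_k\xi_k)$ with $|\xi_k|=1$ and $0<r_k\to0$. Write $p_k=\sum_{i=0}^n\lambda_{k,i}q_{k,i}$ as a convex combination of active vectors. Along a subsequence these data converge to $\xi,\lambda_i,q_i$. By \eqref{mono} we have $\psi\ge\psi(z_k)+f_{t'q_{k,i}}/t'$, and the right side is uniformly smooth near $z_k$. Taylor expansion gives
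\[
0\ge r_k\langle q_{k,i}-p_k,\xi_k\rangle+\frac{r_k^2}{2}\Big[\frac{A(Tp)}T-\frac{A(t'q_i)}{t'}\Big](\xi,\xi)+o(r_k^2).
\]
Dividing by $r_k$ shows $\langle q_i-p,\xi\rangle\le0$ for all $i$, so equality holds whenever $\lambda_i>0$. Averaging with the weights $\lambda_{k,i}$ cancels the first term exactly. Together with \eqref{radial}, this yields
\[
\frac{A(Tp)(\xi,\xi)}T\le\sum_i\lambda_i\frac{A(t'q_i)(\xi,\xi)}{t'}<\sum_i\lambda_i\frac{A(Tq_i)(\xi,\xi)}T .
\]
However, for $t<T$ the vectors $tq_i$ with $\lambda_i>0$ have their convex hull in $I(z)$, and their differences are orthogonal to $\xi$. So \Aw\ gives $A(tp)(\xi,\xi)\ge\sum\lambda_iA(tq_i)(\xi,\xi)$. Letting $t\uparrow T$ gives a contradiction, which proves the claim.

For $t$ slightly larger than $T$, invariance of domain and properness now make $\Psi_t$ a covering. Points far away have one preimage, so $\Psi_t$ is bijective. Then every point of $\Gamma$ arises as in \eqref{onto}, which means that $t$ is good. This contradicts the definition of $T$.

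Thus $T=1$. Since $\psi(x)=0$ and $[p_0,p_1]\subset\partial\psi(x)$, every $p\in[p_0,p_1]$ is minimizing and satisfies $f_p\le\psi$. Let $L\to\infty$.
\end{proof}

\section{Souls of A3w manifolds}\label{S:soul}

In this section we prove Theorem~\ref{T:open}. Let
\[
\mathcal R_z=\{v\in T_zM: tv\in\bar I(z)\text{ for all }t>0\}
\]
be the cone of rays at $z$. For $v\in\mathcal R_z$ put $\beta_v=\lim_{t\to\infty}f_{tv}/t$. This is positively homogeneous in $v$. By \eqref{mono} the limit is increasing, so $\beta_v(y)$ is lower semicontinuous in $(z,v)$.

For $|v|=1$, $\beta_v$ is the Busemann function $\lim_t[t-\dist(\cdot,\gamma_v(t))]$. It is convex and $1$-Lipschitz, and has $v$ as a subgradient at $z$ \cite{CG}. For any Busemann function $\beta$ and any $z$, an asymptotic ray provides a unit $v\in\mathcal R_z$ with $\beta_v\le\beta-\beta(z)$. Finally, Theorem~\ref{T:dasm} shows that $\mathcal R_z$ is convex and that
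\begin{equation}\label{busemann}
\beta_v\le\max[\beta_{v_0},\beta_{v_1}]\qquad\text{for }v_0,v_1\in\mathcal R_z,\ v\in[v_0,v_1].
\end{equation}

\subsection*{Step 1: a convex set whose normal geodesics are rays}
For $o\in M$, let $C_o$ be the set on which $\beta\le\beta(o)$ for every Busemann function $\beta$. It is compact and totally convex \cite{CG}, and $C_{o'}\subset C_o$ whenever $o'\in C_o$. By compactness and Zorn's lemma we may choose $o$ so that $C=C_o$ is minimal. Then $o\in C_{o'}$ for each $o'\in C$, so every Busemann function is constant on $C$.

The convex $1$-Lipschitz function $b=\sup_\beta[\beta-\beta(o)]$ vanishes on $C$ and is positive elsewhere. Asymptotic rays and semicontinuity give
\[
b(z)=\max\{-\beta_v(o):v\in\mathcal R_z,\ |v|=1\}.
\]
For $z\notin C$ the maximizer $v(z)$ is unique. Otherwise the midpoint $v$ of two maximizers has $|v|<1$, and \eqref{busemann} gives the contradiction
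\[
-|v|\,b(z)\le\beta_v(o)\le-b(z).
\]
Uniqueness and semicontinuity make $v(z)$ continuous. Moreover $b\ge b(z)+\beta_{v(z)}$. Hence $v(z)$ is a subgradient of $b$, and $b$ grows at unit rate along the whole ray $\gamma_{v(z)}$.

A convex function with a continuous selection of subgradients is $C^1$. So $b$ is $C^1$ off $C$, with unit gradient $v(z)$. Following an integral curve of $-\nabla b$ shows that $b=\dist(\cdot,C)$. It follows that each point has a unique shortest segment to $C$. It also follows that a geodesic which leaves $C$ and realizes the distance to $C$ for a short time does so forever.

The set $C$ is a manifold, possibly with boundary, whose relative interior is smooth and totally geodesic \cite{CG}. In Steps 2--4 we fix $x$ in this interior and put $V=(T_xC)^\perp$.

\subsection*{Step 2: the injectivity domain is a cylinder}
By Step 1, $V\subset\mathcal R_x$. Conversely, any $v\in\mathcal R_x$ is a subgradient of $\beta_v$, which is constant on $C$, so $v\in V$. The closed convex set $\bar I(x)$ thus has recession cone $V$. Hence
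\begin{equation}\label{cylinder}
\bar I(x)=D+V,\qquad D\subset T_xC\ \text{ compact and convex,}
\end{equation}
and $I(x)$ is its interior.

Let $v\in V$ be a unit vector. The ray $\gamma_v$ has no focal points of $C$, and $b$ is smooth near $\gamma_v(t)$ for $t>0$. There its Hessian $B(t)$ is nonnegative and satisfies $B'+B^2+R_{\dot\gamma_v}=0$. Let $w(t)$ be the parallel translate of $w\in T_xC$. The function $\langle Bw,w\rangle$ is nonnegative and nonincreasing. It tends to $0$ as $t\downarrow0$, since $C$ is totally geodesic. So it vanishes identically, and the Riccati equation gives $R_{\dot\gamma_v}w(t)=0$. By \eqref{parallel},
\begin{equation}\label{Gvw}
G(v)w=0=R_vw\qquad\text{for all }v\in V,\ w\in T_xC .
\end{equation}

\subsection*{Step 3: flat strips extend to the cut locus}
We claim that
\begin{equation}\label{strip}
G(w+v)w=G(w+v)v=0\qquad\text{for }w\in\operatorname{int}D,\ v\in V .
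\end{equation}
By \eqref{basic} we may assume $w,v\ne0$. Put $p=w+v$ and $q=|p|^2v/|v|^2$. The segment $[p,q]$ lies in $I(x)$ and is orthogonal to $p$, so $G(\cdot)(p,p)$ is convex on it. This function is nonnegative, and it vanishes at both ends by \eqref{basic} and \eqref{Gvw}. Hence it vanishes on the segment. For $p'\in(p,q]$ the form $G(p')$ then annihilates both $p$ and $p'$, hence both $w$ and $v$. Letting $p'\to p$ proves \eqref{strip}.

By \eqref{parallel}, the parallel translates of $w$ and $v$ along $\gamma_{w+sv}$ are Jacobi fields, and they span planes of zero curvature. Let $Z(s,t)$ be the translate of $v$ along $\gamma_{w+sv}(t)$. The variation field is then $\partial_s=tZ$. In nonnegative curvature the tensor $R$ vanishes on any three vectors lying in a plane of zero curvature. So $D_tD_sZ=R(\partial_t,\partial_s)Z=0$, and therefore $D_sZ=0$. Taking $t=1$, and passing to the limit when $w\in\partial D$, we obtain
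\begin{equation}\label{lines}
s\mapsto\exp_x(w+sv)\ \text{ is a geodesic of speed $|v|$, for all }w\in D,\ v\in V .
\end{equation}

\subsection*{Step 4: the convex set has no boundary}

\begin{lemma}[\bf A height function]\label{L:height}
The formula $h(\exp_x(w+v))=|v|$, for $w\in D$ and $v\in V$, defines a $1$-Lipschitz function on $M$.
\end{lemma}

\begin{proof}
Suppose $\exp_x(w_1+v_1)=\exp_x(w_2+v_2)$. By symmetry, $h$ is well defined if we show $|v_2|\ge s_0:=|v_1|$, and we may assume $s_0>0$. Put $a=|w_1|$. By \eqref{lines}, $y(s)=\exp_x(w_1+sv_1/s_0)$ is a unit speed geodesic, and $\dist^2(x,y(s))=a^2+s^2$.

Let $p$ be any minimizing vector from $x$ to $y(s)$. Let $e(t)$ be the parallel field along $\gamma_p$ with $e(1)=\dot y(s)$. The first variation formula gives $\langle p,e(0)\rangle=s$. For small $\sigma>0$ consider the curve
\[
t\mapsto\exp_{\gamma_p(t)}(\sigma t\,e(t)),\qquad0\le t\le1,
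\]
which joins $x$ to $y(s+\sigma)$. As a function of $\sigma$, its velocity is a Jacobi field whose normal part has zero initial derivative. By Rauch's second comparison theorem \cite{CE}, its speed is at most
\[
|p+\sigma e(0)|=\sqrt{a^2+(s+\sigma)^2}=\dist(x,y(s+\sigma)).
\]
So it is a minimizing geodesic, and its initial velocity is $p+\sigma e(0)$.

The permitted size of $\sigma$ is uniform for bounded $s$. By iteration we obtain a unit speed polygonal path $p(s)$ in $\bar I(x)$, for $s\ge s_0$, with $p(s_0)=w_2+v_2$ and $|p(s)|^2=a^2+s^2$. Its direction $p/|p|$ moves with speed $a/(a^2+s^2)$, so it travels the total angle $\arccos(s_0/|p(s_0)|)$. The limiting direction lies in $V$ because $D$ is bounded. Hence $|v_2|\ge s_0$.

The function $h$ is continuous, since $\exp_x:\bar I(x)\to M$ is proper and onto. Let $p=w+v\in I(x)$ with $v\ne0$. The parallel translate $v(t)$ along $\gamma_p$ is a Jacobi field, so its inner product with any Jacobi field is affine in $t$. Thus $\langle E_p\eta,v(1)\rangle=\langle\eta,v\rangle$ for all $\eta$, which says that $\nabla h=v(1)/|v|$ at $\exp_xp$.

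So $h$ is smooth with unit gradient off the closed set $\exp_x(\partial I(x)\cup D)$. By \eqref{cylinder} this set has $\sigma$-finite $(n-1)$-dimensional Hausdorff measure. In a chart, almost every line in each coordinate direction meets it in a countable set. Therefore $h$ is locally Lipschitz, and hence $1$-Lipschitz.
\end{proof}

Let $w\in D$ and let $\gamma$ be any ray in $M$. Write $\gamma(t)=\exp_x(w_t+v_t)$ according to \eqref{cylinder}. Since $w_t$ is bounded, as $t\to\infty$ Lemma~\ref{L:height} gives
\[
\dist(x,\gamma(t))=|v_t|+o(1)\le\dist(\exp_xw,\gamma(t))+o(1).
\]
Thus $\beta(\exp_xw)\le\beta(x)$ for every Busemann function $\beta$. In other words, $\exp_xD\subset C$.

The injectivity radius of $M$ has a positive lower bound $r$ on $C$. We have shown that every geodesic tangent to $C$ at an interior point stays in $C$ for length $r$. But a geodesic running from an interior point to a nearby boundary point leaves $C$ immediately afterwards \cite{CG}. So $C$ has no boundary, and $S:=C$ is a soul. By Step 1, $\exp^\perp$ is bijective and has no critical points. This proves Theorem~\ref{T:open}(1).

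\subsection*{Step 5: the metric}
Fix $x\in S$, so that $V=\nu_x$. Under the hypotheses of Theorem~\ref{T:open}(2) we claim that
\begin{equation}\label{convexV}
p\mapsto G(p)(\xi,\xi)\ \text{ is convex on $V$, for every }\xi\in V .
\end{equation}
This is immediate if $M$ is non-negatively cross-curved. If $M$ is not contractible, then $\dim S>0$, and we choose a unit vector $w\in T_xS$. Let $p,\eta\in V$ and let $\epsilon>0$ be small. The vectors
\[
\eta+\epsilon w\qquad\text{and}\qquad\xi-\epsilon^{-1}\langle\xi,\eta\rangle w
\]
are orthogonal. By \eqref{Gvw} and \eqref{strip}, $G(p+s(\eta+\epsilon w))$ annihilates $w$ for $0\le s\le1$. Hence \Aw\ says that $G(p+s(\eta+\epsilon w))(\xi,\xi)$ is convex in $s\in[0,1]$. Letting $\epsilon\to0$ proves \eqref{convexV}.

Now fix $v,\xi\in V$. The convex function $G(\cdot)(v,v)$ on $V$ vanishes on the whole line $\R v$, so it is constant on every parallel line. Using \eqref{basic} twice, we find
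\begin{align*}
\epsilon^2\,G(v+\epsilon\xi)(\xi,\xi)&=G(v+\epsilon\xi)(v,v)\\
&=G(\epsilon\xi)(v,v)=\tfrac13\epsilon^2\langle R_v\xi,\xi\rangle+O(\epsilon^3).
\end{align*}
Divide by $\epsilon^2$ and let $\epsilon\to0$. Together with \eqref{Gvw}, this gives $G(v)=\frac13R_v$ on all of $T_xM$, for every $v\in V$. Then $A(tv)/t=\Id/t-tR_v/3$, and \eqref{radial} at $t=1$ becomes
\[
(E_v^*E_v)^{-1}=\Id+\tfrac13R_v .
\]

Finally, the differential of $\exp^\perp$ at $v$ equals $E_v$ under the identification $T_v\nu=T_xM$. This is clear on vertical vectors. Both maps send $w\in T_xS$ to its parallel translate along $\gamma_v$, because that translate is a Jacobi field. This proves \eqref{formula} and completes the proof of Theorem~\ref{T:open}. \qed

\begin{proof}[\bf Proof of Corollary~\ref{C:open}]
1) The soul is a point, and \eqref{formula} gives the metric in global normal coordinates. The volume density is $\det(\Id+\frac13R_v)^{-1/2}$. Under positive curvature this is comparable to $|v|^{1-n}$ for large $|v|$, so the volume of balls grows linearly.

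2) If the soul is a circle, then $R_v=0$ by \eqref{Gvw} and $M$ is flat. If it is a point, \eqref{formula} reads
\[
dr^2+\frac{r^2}{1+kr^2}\,d\theta^2\qquad\text{for some }k\ge0 .
\]
This is the quotient of $\R^3$ by the motions $(r,\theta,z)\mapsto(r,\theta+\sqrt k\,s,z+s)$. Conversely, these surfaces and all complete flat surfaces are Riemannian submersion quotients of Euclidean space. They are non-negatively cross-curved by \cite[Theorem 1.2]{KM}.

3) Let $k$ be the rank of $\nu$ and let $P$ be its orthonormal frame bundle, so that $\nu=(P\times\R^k)/O(k)$. The dual of the vertical space $\mathfrak{so}(\nu_x)$ of $P$ is $\Lambda^2\nu_x$, through the pairing $(v\wedge\alpha)(Z)=\langle Zv,\alpha\rangle$. Give this dual the inner product defined by one third of the curvature operator. Declare the horizontal spaces to be orthogonal to the vertical ones and isometric to the tangent spaces of $S$.

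A covector $(\omega,\alpha)\in T_xS\oplus\nu_x$ at $v\in\nu$ pulls back to $(\omega,v\wedge\alpha,\alpha)$ on $P\times\R^k$. Its squared norm is
\[
|\omega|^2+\tfrac13\langle R_v\alpha,\alpha\rangle+|\alpha|^2 .
\]
This is the norm dual to \eqref{formula}, so $P\times\R^k\to M$ is a Riemannian submersion.
\end{proof}

\begin{thebibliography}{FRV2}

\bibitem[Ar]{Ar} V.~I. Arnold, \emph{On the arrangement of ovals of real plane algebraic curves, involutions of four-dimensional smooth manifolds, and the arithmetic of integral quadratic forms}, Funct. Anal. Appl. 5 (1971), 169--176.

\bibitem[AS]{AS} M.~F. Atiyah and I.~M. Singer, \emph{The index of elliptic operators III}, Ann. of Math. 87 (1968), 546--604.

\bibitem[BS]{BS} A. Borel and J.-P. Serre, \emph{Th\'eor\`emes de finitude en cohomologie galoisienne}, Comment. Math. Helv. 39 (1964), 111--164.

\bibitem[Br]{Br} G.~E. Bredon, \emph{Introduction to compact transformation groups}, Academic Press, 1972.

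\bibitem[Ch]{Ch} J. Cheeger, \emph{Some examples of manifolds of nonnegative curvature}, J. Differential Geom. 8 (1973), 623--628.

\bibitem[CE]{CE} J. Cheeger and D.~G. Ebin, \emph{Comparison theorems in Riemannian geometry}, North-Holland, 1975.

\bibitem[CG]{CG} J. Cheeger and D. Gromoll, \emph{On the structure of complete manifolds of nonnegative curvature}, Ann. of Math. 96 (1972), 413--443.

\bibitem[FRV]{FRV} A. Figalli, L. Rifford and C. Villani, \emph{Necessary and sufficient conditions for continuity of optimal transport maps on Riemannian manifolds}, Tohoku Math. J. 63 (2011), 855--876.

\bibitem[FRV2]{FRV2} A. Figalli, L. Rifford and C. Villani, \emph{Nearly round spheres look convex}, Amer. J. Math. 134 (2012), 109--139.

\bibitem[GZ]{GZ} K. Grove and W. Ziller, \emph{Curvature and symmetry of Milnor spheres}, Ann. of Math. 152 (2000), 331--367.

\bibitem[K]{K} Y.-H. Kim, \emph{Counterexamples to continuity of optimal transportation on positively curved Riemannian manifolds}, Int. Math. Res. Not. (2008); arXiv:0709.1653.

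\bibitem[KM]{KM} Y.-H. Kim and R.~J. McCann, \emph{Towards the smoothness of optimal maps on Riemannian submersions and Riemannian products (of round spheres in particular)}, J. Reine Angew. Math. 664 (2012), 1--27; numbering as in arXiv:0806.0351.

\bibitem[KM2]{KM2} Y.-H. Kim and R.~J. McCann, \emph{Continuity, curvature, and the general covariance of optimal transportation}, J. Eur. Math. Soc. 12 (2010), 1009--1040.

\bibitem[LPZ]{LPZ} N. Lebedeva, A. Petrunin and V. Zolotov, \emph{Bipolar comparison}, Geom. Funct. Anal. 29 (2019), 258--282.

\bibitem[Le]{Le} P.~W.~Y. Lee, \emph{New computable necessary conditions for the regularity theory of optimal transportation}, SIAM J. Math. Anal. 42 (2010); arXiv:0912.4795.

\bibitem[L]{L} G. Loeper, \emph{On the regularity of solutions of optimal transportation problems}, Acta Math. 202 (2009), 241--283.

\bibitem[MTW]{MTW} X.-N. Ma, N.~S. Trudinger and X.-J. Wang, \emph{Regularity of potential functions of the optimal transportation problem}, Arch. Ration. Mech. Anal. 177 (2005), 151--183.

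\bibitem[O1]{O1} OpenAI, \emph{Global support and convex injectivity domains under weak MTW}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem[O2]{O2} OpenAI, \emph{Uniform bi-H\"older transport from weak MTW}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem[P]{P} G. Perelman, \emph{Proof of the soul conjecture of Cheeger and Gromoll}, J. Differential Geom. 40 (1994), 209--212.

\bibitem[TW]{TW} N.~S. Trudinger and X.-J. Wang, \emph{On the second boundary value problem for Monge--Amp\`ere type equations and optimal transportation}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 8 (2009), 143--174.

\bibitem[VZ]{VZ} L. Verdiani and W. Ziller, \emph{Concavity and rigidity in non-negative curvature}, J. Differential Geom. 97 (2014), 349--375.

\bibitem[V]{V} C. Villani, \emph{Optimal transport: old and new}, Springer, 2009.

\end{thebibliography}

\end{document}
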